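\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmq}[thm]{Remark}
\newtheorem{assum}[thm]{Assumptions}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{On Maxwell's equations outside convex obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove global in time Strichartz estimates, without loss and for all Euclidean pairs of finite exponents, for Maxwell's equations outside any smooth, compact, convex perfect conductor in $\R^3$. The curvature may vanish to any order. We obtain them from sharp local estimates, valid in every dimension, for systems of wave equations with mixed Dirichlet--Robin boundary conditions. These include the Neumann problem.
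\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be an open set and let $\Box=\partial_t^2-\Delta$. Strichartz estimates control a solution of $\Box u=0$ on $I\times\Omega$ by its initial data:
\begin{equation}\label{str}
\|u\|_{L^q(I,L^p(\Omega))}\le C\big(\|u(0)\|_{H^\gamma}+\|\partial_tu(0)\|_{H^{\gamma-1}}\big).
\end{equation}
We call $(q,p)$ \emph{admissible} if $2<q,p<\infty$ and $\frac2q+\frac{n-1}p\le\frac{n-1}2$, and \emph{sharp} if moreover equality holds. Throughout, $\gamma$ is the exponent given by scaling,
\[
\gamma=n\Big(\frac12-\frac1p\Big)-\frac1q .
\]
On $\R^n$, \eqref{str} holds for all admissible pairs, globally in time if homogeneous norms are used. This goes back to Strichartz \cite{St}; see Ginibre and Velo \cite{GV}, Lindblad and Sogge \cite{LS}, and Keel and Tao \cite{KT}.

In the presence of a boundary the answer depends on its shape. Blair, Smith and Sogge \cite{BSS} proved \eqref{str} on general smooth domains for a smaller set of pairs, and gliding rays do produce losses (Ivanovici \cite{Iv1}). Outside a \emph{strictly} convex obstacle with \emph{Dirichlet} condition, Smith and Sogge \cite{SS95} recovered the Euclidean estimates from the Melrose--Taylor parametrix, and Ivanovici \cite{Iv2} did so for the Schr\"odinger equation. The wave estimates were made global in \cite{SS00,Bu,Me}. Both hypotheses matter in these proofs. For the Neumann condition on a strictly concave boundary, Blair \cite{Bl} obtained the pairs which are not sharp, and expected the sharp ones to hold as well. For vanishing curvature, Iandoli and Ivanovici \cite{II} treated the Dirichlet problem outside a circular cylinder.

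Less is known for Maxwell's equations. On a perfect conductor some components of the field satisfy a Dirichlet condition and the others a Robin condition, and the splitting varies along the boundary. Burq and Schippa \cite{BS} proved local in time estimates on smooth domains of $\R^3$ for $\frac3q+\frac2p\le1$, with an arbitrarily small loss of derivatives. Fang and Waters \cite{FW} studied dispersion outside a ball. Recently Oltman, Spence, Wunsch and Zou \cite{OSWZ} established the high frequency resolvent bound outside a non-trapping conductor. To our knowledge, the Euclidean range of Strichartz estimates was not known even outside strictly convex conductors. We prove here that convexity alone suffices.

\begin{assum}\label{as1}
Let $K\subset\R^n$, $n\ge2$, be a compact convex set with non-empty interior and $C^\infty$ boundary $\Sigma$. Let $\Omega=\R^n\setminus K$ and let $\nu$ be the unit normal pointing into $\Omega$. Let $\Pi(y)$ and $V(y)$, $y\in\Sigma$, be smooth families of orthogonal projections and of Hermitian matrices on $\mathbb C^d$. We denote by $L$ the self-adjoint realization of $-\Delta$ in $L^2(\Omega,\mathbb C^d)$ with boundary conditions
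\begin{equation}\label{bc}
\Pi u=0,\qquad(1-\Pi)(\partial_\nu u-Vu)=0\qquad\text{on }\Sigma .
\end{equation}
Its form is $\int_\Omega|\nabla u|^2+\int_\Sigma\langle Vu,u\rangle$. The spaces $H^s_L$ are defined by the powers of $L+c_0\ge1$.
\end{assum}

\begin{thm}\label{thmloc}
Under the Assumptions \ref{as1}, let $(q,p)$ be sharp admissible and let $c\in\R$. There exists $C>0$ such that every solution of $\partial_t^2u+Lu+cu=0$ satisfies
\[
\|u\|_{L^q([0,1],L^p(\Omega))}\le C\big(\|u(0)\|_{H_L^\gamma}+\|\partial_tu(0)\|_{H_L^{\gamma-1}}\big).
\]
\end{thm}

\begin{rmq}
The choice $\Pi=V=0$ is the Neumann problem. Thus Theorem \ref{thmloc} gives the wave estimates expected in \cite{Bl} for Euclidean obstacles, without strict convexity. The square of the Dirac operator with MIT bag condition is also of the form $L+c$; see \cite{ALR}. We do not treat curved metrics, nor the endpoint $q=2$ in dimensions $n\ge4$.
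\end{rmq}

The proof of Theorem \ref{thmloc} uses no glancing parametrix. At frequency $\lambda$ we cut a neighborhood of $\Sigma$ into cells, made of a layer at distance $\delta$ from $\Sigma$ and a time interval of length $\lambda\delta^2$. Convexity is then used in two ways.

Firstly, a bounded function of the generator of dilations along the normals gives a positive commutator. It yields bounds for the low normal frequencies of $u$ which are square summable over the cells. Observables of this kind were used in $\R^n$ by Soffer \cite{So}, and the sign is the one behind the complex scaling of Harg\'e and Lebeau \cite{HL} and of Sj\"ostrand and Zworski \cite{SZ}. Localized energy estimates in thin collars also appear in \cite{Bl}.

Secondly, $K$ lies on one side of each tangent plane. Along the corresponding normal we split $u$ into incoming and outgoing free waves, in the spirit of Isozaki and Kitada \cite{IK}, and an evanescent remainder. The remainder is smooth at scale $\delta$ in the normal variable, uniformly over the cells. We combine the two bounds by choosing, in each cell, a frequency threshold which depends on the solution. Since $p,q>2$, the result can be summed.

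Our main result is global in time.

\begin{assum}\label{as2}
Let $K$, $\Sigma$, $\Omega$ be as above, with $n=3$. Let $\A(E,B)=(i\curl B,-i\curl E)$ be the self-adjoint Maxwell operator in $L^2(\Omega,\mathbb C^6)$, with domain $H_0(\curl)\times H(\curl)$. Its kernel consists of the stationary fields, and we set $\HH=(\ker\A)^\perp$.
\end{assum}

\begin{thm}\label{thmmax}
Under the Assumptions \ref{as2}, let $2<q,p<\infty$ satisfy $\frac1q+\frac1p\le\frac12$. There exists $C>0$ such that, for all $u_0\in\HH\cap D(|\A|^\gamma)$, the solution $(E,B)=e^{-it\A}u_0$ of
\[
\left\{\begin{array}{l}
\partial_tE=\curl B,\quad\partial_tB=-\curl E\quad\text{on }\R\times\Omega,\\
\nu\times E|_\Sigma=0,\quad(E,B)|_{t=0}=u_0,
\end{array}\right.
\]
satisfies
\[
\|(E,B)\|_{L^q(\R,L^p(\Omega))}\le C\,\||\A|^\gamma u_0\|_{L^2(\Omega)} .
\]
\end{thm}

The exponents and the regularity are those of $\R^3$. To pass from the boundary estimate to Theorem \ref{thmmax} we combine local energy decay with the Christ--Kiselev lemma, as in \cite{SS00,Bu,Me} and, for the Schr\"odinger equation, \cite{Iv2}. We include a proof of local energy decay at all frequencies. Its high frequency part can also be deduced from \cite{OSWZ}.

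\section{Estimates for the wave equation near a convex boundary}

This section contains the proof of Theorem \ref{thmloc}. The Assumptions \ref{as1} are in force and $(q,p)$ is sharp, so that
\[
(n-1)\Big(\frac12-\frac1p\Big)=\frac2q<1,\qquad 0<\gamma<1 .
\]
A norm without subscript is the $L^2$ norm in all variables.

\subsection{Preliminaries. Reduction to a neighborhood of the boundary}

In $\R^n$ we use the Strichartz estimate and the local energy decay (see \cite{KT} and \cite{SS00}):
\begin{equation}\label{free}
\|e^{it|D|}w_0\|_{L^q(\R,L^p)}\lesssim\|w_0\|_{\dot H^\gamma},\qquad\|e^{it|D|}w_0\|_{L^2(\R\times B_R)}\lesssim_R\|w_0\|.
\end{equation}
We also use the Christ--Kiselev lemma \cite{CK}: if an operator with locally integrable kernel $K(t,s)$ maps $L^2(\R,X)$ to $L^q(\R,Y)$, where $X,Y$ are Banach spaces and $q>2$, then so does the operator with kernel $1_{s<t}K(t,s)$.

We say that a function \emph{has frequency $\lambda$} if its Fourier transform in $t$ is supported in $\lambda/4\le|\tau|\le4\lambda$. Such functions obey Bernstein's inequalities in $t$. If $v_\lambda$ has frequency $\lambda\in2^{\mathbb Z}$, then for all $2\le q,p<\infty$
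\begin{equation}\label{lp}
\Big\|\sum_\lambda v_\lambda\Big\|_{L^qL^p}^2\lesssim\sum_\lambda\|v_\lambda\|_{L^qL^p}^2,
\end{equation}
by the mixed norm Littlewood--Paley inequality in $t$ \cite{BCP} and Minkowski's inequality. Let $Q=\theta(|D|/\lambda)$, where $\theta\in C_0^\infty(0,\infty)$ equals $1$ on $[1/8,8]$. At frequency $\lambda$ we have
\begin{equation}\label{ell}
\big||\xi|^2-\tau^2\big|\gtrsim\lambda^2+|\xi|^2\qquad\text{if }|\xi|\notin(\lambda/8,8\lambda).
\end{equation}
Fix a real Schwartz function $\eta$ with $\eta\ge1$ on $[0,1]$ and $\operatorname{supp}\hat\eta\subset[-\frac1{16},\frac1{16}]$. For $I=[t_I,t_I+T]$ set $\eta_I(t)=\eta((t-t_I)/T)$.

\begin{lemma}\label{lemfree}
Let $\lambda\ge1$. Suppose that all derivatives of $h$ belong to $L^2(\R^{1+n})$ and that its time spectrum lies in $\lambda/3\le|\tau|\le3\lambda$. If $|I|=T\ge1/\lambda$, then
\begin{align}
\|h\|_{L^q(I,L^p)}&\lesssim\lambda^\gamma\big(\|h\|_{L^\infty L^2}+\lambda^{-1}T\|\Box h\|_{L^\infty L^2}\big),\label{win}\\
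\|h\|_{L^q(\R,L^p)}&\lesssim\lambda^\gamma\big(\|h\|+\lambda^{-1}\|\Box h\|\big).\label{glob}
\end{align}
\end{lemma}

\begin{proof}
The function $v=\eta_Ih$ has frequency $\lambda$, and we claim that $\|v\|_{L^qL^p}\lesssim\lambda^{\gamma-1}\|\Box v\|_{L^1L^2}$. For the part $|\xi|\ge\lambda/8$ this follows from Duhamel's formula, \eqref{free} and $\gamma<1$. By \eqref{ell}, the other part has $L^2$ norm $\lesssim\lambda^{-2}\|\Box v\|\lesssim\lambda^{-3/2}\|\Box v\|_{L^1L^2}$, and Bernstein's inequalities in $t$ and $x$ cost $\lambda^{\gamma+1/2}$. Expanding $\Box(\eta_Ih)$ gives \eqref{win}. Taking $T=1$ and summing the squares over unit intervals gives \eqref{glob}.
\end{proof}

Near $\Sigma$ we write $x=y+r\nu(y)$ with $y\in\Sigma$ and $|r|<4r_0$, where $r_0$ is small and depends only on $K$. By convexity, the shape operator $S=d\nu$ is non-negative. Set $a(r)=(1+rS)^{-1}$. The volume element is $J\,dr\,dy$ with $J=\det(1+rS)\simeq1$, and $\Box$ differs by a first order operator from
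\[
P=\partial_t^2-\partial_r^2-\dv_y\big(a(r)^2\nabla_y\,\cdot\,\big).
\]
Here $\dv_y$ and $\nabla_y$ are taken on $\Sigma$ and act on each Cartesian component. Note that
\begin{equation}\label{alg}
a(r)^2-a(r')^2=(r'-r)\,S\,\big(a(r)^2a(r')+a(r)a(r')^2\big).
\end{equation}

\begin{assum}\label{as3}
Let $\lambda$ be large. The function $u:\R\times\overline\Omega\to\mathbb C^d$ is smooth and supported in $r\le r_0$, and its time spectrum lies in $\lambda/3\le|\tau|\le3\lambda$. With $f=\Box u$, we have for all $\alpha$ and for $\varrho\in\{2,\infty\}$
\[
\|\partial^\alpha u\|_{L^\varrho L^2}+\lambda^{-1}\|\partial^\alpha f\|_{L^\varrho L^2}\le C_\alpha\lambda^{|\alpha|},\qquad
\re\int_{\R\times\Sigma}\langle\partial_\nu u,u\rangle\ge-C_0\lambda .
\]
\end{assum}

\begin{prop}\label{propmain}
Under the Assumptions \ref{as3}, $\|u\|_{L^q(\R,L^p(\Omega))}\le C\lambda^\gamma$, where $C$ depends only on $K,q,d$ and the constants $C_\alpha$.
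\end{prop}

The boundary condition enters only through the last inequality in the Assumptions \ref{as3}. This inequality follows from the other bounds when \eqref{bc} holds. Indeed, then $|\langle\partial_\nu u,u\rangle|\lesssim|u|^2$ on $\Sigma$, and $\|u\|^2_{L^2(\R\times\Sigma)}\lesssim\|u\|\|\partial_ru\|\lesssim\lambda$.

Let us first deduce Theorem \ref{thmloc}. Elliptic regularity for \eqref{bc} and Sobolev embedding handle any bounded part of the spectrum of $L$. The rest of the solution is a sum of terms $u_\lambda=e^{\pm it\sqrt{L+c}}g_\lambda$, where $\lambda$ is large and dyadic and $g_\lambda$ is spectrally localized to $\lambda/2\le\sqrt{L+c}\le2\lambda$. Normalize $\|g_\lambda\|=1$. Fix $\chi\in C_0^\infty(\R^n)$, equal to $1$ near $K$ and vanishing where $\operatorname{dist}(x,K)\ge r_0$. By elliptic regularity, $\chi\eta(t)u_\lambda$ satisfies the Assumptions \ref{as3}, while \eqref{glob} applies to $(1-\chi)\eta(t)u_\lambda$. Hence $\|\eta u_\lambda\|_{L^qL^p}\lesssim\lambda^\gamma\|g_\lambda\|$, and \eqref{lp} concludes the proof.

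It remains to prove Proposition \ref{propmain}.

\subsection{Smoothing effect in the normal direction}

In this subsection norms and scalar products refer to $dt\,dr\,dy$. For a function of $r>0$ set
\[
\N\phi(r)=r^{-2}\int_0^rs\,\phi(s)\,ds .
\]

\begin{lemma}\label{lemsm}
Let $v$ be supported in $r\le r_0$, with all derivatives in $L^2(\R\times\Omega)$. Set $Y=r^{1/2}S^{1/2}a\nabla_yv$. Then
\[
\|\N\partial_rv\|^2+\|\N Y\|^2\lesssim\|Pv\|\|v\|+\max\Big(0,-\re\int_{\R\times\Sigma}\langle\partial_rv,v\rangle\Big).
\]
\end{lemma}

\begin{proof}
The dilations $D_s\phi(r)=e^{s/2}\phi(e^sr)$ form a unitary group on $L^2(0,\infty)$. The map $\phi\mapsto r^{1/2}\phi$ and the variable $\log r$ turn them into translations; let $\xi$ be the dual variable. Put $k(s)=e^{-2|s|}/s$ and $G=\int_{|s|>\epsilon}k(s)D_s\,ds$. This operator is skew-adjoint and bounded uniformly in $\epsilon$. Moreover $(Gv)|_{r=0}=c_\epsilon v|_{r=0}$, where
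\[
c_\epsilon=\int_{|s|>\epsilon}k(s)\sinh(s/2)\,ds
\]
is positive and bounded. Since $\re(\partial_tv,G\partial_tv)=0$, integration by parts gives
\begin{equation}\label{comm}
\re(Pv,Gv)=\re(\partial_rv,\partial_rGv)+\re(a^2\nabla_yv,G\nabla_yv)+c_\epsilon\re\int_{\R\times\Sigma}\langle\partial_rv,v\rangle .
\end{equation}
For $0<\ell\le1$ let $\mathcal K_\ell=\int k(s)\sinh(\ell s)D_s\,ds$. Its symbol is
\[
\int_{-\ell}^\ell\frac{2-c}{(2-c)^2+\xi^2}\,dc\simeq_\ell\langle\xi\rangle^{-2}.
\]
The symbol of $\N=\int_{-\infty}^0e^{3s/2}D_s\,ds$ is $(3/2+i\xi)^{-1}$. So $(\phi,\mathcal K_\ell\phi)^{1/2}$ and $\|\N\phi\|$ are both equivalent to the $H^{-1}$ norm in the variable $\log r$.

We have $\partial_rD_s=e^sD_s\partial_r$, and $\re(\phi,D_s\phi)$ is even in $s$. Thus the first term on the right of \eqref{comm} tends to $(\partial_rv,\mathcal K_1\partial_rv)$ as $\epsilon\to0$. As $k$ is odd, the second term equals
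\[
\frac12\int_{|s|>\epsilon}k(s)\re\big((a(r)^2-a(e^sr)^2)\nabla_yv,D_s\nabla_yv\big)\,ds .
\]
By \eqref{alg} and $e^sr-r=2\sinh(s/2)\,r^{1/2}(e^sr)^{1/2}$, it tends to $2\re(aY,\mathcal K_{1/2}Y)$. Cut off to $r\le2r_0$, the matrix $a-1$ and its derivative with respect to $\log r$ are $O(r_0)$. It therefore acts on $H^{-1}$ with norm $O(r_0)$, and $\re(aY,\mathcal K_{1/2}Y)\gtrsim\|\N Y\|^2$ if $r_0$ is small.
\end{proof}

We record two properties of $\N$. Since $\phi=r^{-1}\partial_r(r^2\N\phi)$, for any scalar or matrix function $b$ we have
\begin{equation}\label{test}
\Big|\int b\phi\,dr\Big|\lesssim\delta^{1/2}\|\N\phi\|_{L^2(\delta,4\delta)}\quad\text{if }\operatorname{supp}b\subset[\delta,4\delta],\ \ |b|+\delta|b'|\lesssim1 .
\end{equation}
Next, the mean $r^{-1}\int_0^rv$ equals $v-r\N\partial_rv$, and its derivative is $\N\partial_rv$. Hence
\begin{equation}\label{poinc}
\|v-v|_{r=0}\|_{L^2(0,\delta)}\le2\delta\|\N\partial_rv\|_{L^2(0,\delta)} .
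\end{equation}
We also need a bound for free waves on a single layer.

\begin{lemma}\label{lemY}
Let $\lambda\ge1$, $4\delta\le r_0$, $w=e^{\pm it|D|}Qw_0$, and let $b$ be a scalar function as in \eqref{test}. Then
\[
\Big\|\int b(r)S^{1/2}\nabla_y(Jw)\,dr\Big\|_{L^2(\R\times\Sigma)}\lesssim\lambda^{1/2}\|w_0\| .
\]
\end{lemma}

\begin{proof}
Let $v$ be the product of $Jw$ with a cutoff in $r$, equal to $1$ for $|r|\le r_0$ and supported in $|r|<2r_0$. By \eqref{free}, $\|v\|+\lambda^{-1}\|Pv\|\lesssim\|w_0\|$. We repeat the previous computation for $r\in\R$, with
\[
Gv(r)=\int_{|s|>\epsilon}e^{-|s|/\delta}v(r+s)\,\frac{ds}s .
\]
There is no boundary term, and $G$ commutes with $\partial_r$. By \eqref{alg}, $\re(Pv,Gv)$ tends to $\re(aZ,\mathcal KZ)$, where $Z=S^{1/2}a\nabla_yv$ and $\mathcal K=2\delta\langle\delta D_r\rangle^{-2}$. After a cutoff, $a-1$ and $\delta\partial_ra$ are $O(r_0)$, so as before
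\[
\delta\|\langle\delta D_r\rangle^{-1}Z\|^2\lesssim\lambda\|w_0\|^2 .
\]
We conclude by pairing $Z$ with $ba^{-1}$, which satisfies $\|\langle\delta D_r\rangle(ba^{-1})\|_{L^2_r}\lesssim\delta^{1/2}$.
\end{proof}

\subsection{The low normal frequencies}

Let $u$ satisfy the Assumptions \ref{as3}. Set $\delta_*=\lambda^{-1/2}$, and let $\mathcal D$ be the set of numbers $\delta=2^{-j}\delta_*$, $j\ge0$, such that $\delta\ge1/\lambda$. For $\delta\in\mathcal D$ we divide the time axis into intervals $I$ of length $T=\lambda\delta^2\in[1/\lambda,1]$. With $Y=r^{1/2}S^{1/2}a\nabla_yu$, define
\[
e=\lambda^{-1}\big(|\N\partial_ru|^2+|\N Y|^2\big)+\lambda^{-3}|\N\partial_r\partial_tu|^2+\lambda^{-2}|f|^2+\sum_{|\alpha|\le2}\lambda^{-2|\alpha|}|\partial^\alpha u|^2,
\]
\[
c_{\delta,I}^2=\int_\R\int_\delta^{4\delta}\int_\Sigma\Big\langle\frac{t-t_I}T\Big\rangle^{-2}e\,dy\,dr\,dt .
\]
Lemma \ref{lemsm} and the frequency localization show that $e$ has bounded integral. Therefore
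\begin{equation}\label{sumc}
\sum_{\delta,I}c_{\delta,I}^2\lesssim1 .
\end{equation}

\begin{prop}\label{proplow}
Let $\psi\in C_0^\infty([\delta,4\delta])$ satisfy $\int\psi=0$ and $|\psi^{(j)}|\le\delta^{-1-j}$ for $j\le2$. Then $A(t,y)=\int\psi(r)u(t,r,y)\,dr$ satisfies
\[
\delta^{1/p}\|A\|_{L^q(I,L^p(\Sigma))}\lesssim\lambda^\gamma c_{\delta,I}.
\]
\end{prop}

\begin{proof}
Write $c=c_{\delta,I}$. Let $b$ be a bump function at scale $\delta$, supported in $[\delta,4\delta]$, with $\int b=\delta$. We regard
\[
h=\eta_I(t)\,b(r)\,A(t,y)
\]
as a function on $\R^{1+n}$; it has frequency $\lambda$. Set $P_0=\partial_t^2-\partial_r^2-\dv_y((1-2rS)\nabla_y\,\cdot\,)$. For $r\le4\delta$, the operator $\Box-P_0$ is the sum of a first order operator with bounded coefficients and of a tangential second order operator with coefficients $O(r^2)=O(1/\lambda)$. In particular $|P_0u|\lesssim\lambda e^{1/2}$ there. A direct computation gives
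\[
P_0(bA)=b\int\psi P_0u\,dr'+b\int\psi''u\,dr'-b''A+2b\dv_yS\Big(r\nabla_yA-\int r'\psi\nabla_yu\,dr'\Big).
\]
Since $\psi$ has mean zero, one integration by parts and \eqref{test} give
\[
|A|+\delta^2\Big|\int\psi''u\,dr\Big|\lesssim\delta^{1/2}\|\N\partial_ru\|_{L^2(\delta,4\delta)},\qquad|\partial_tA|\lesssim\delta^{1/2}\|\N\partial_r\partial_tu\|_{L^2(\delta,4\delta)} .
\]
Consequently
\begin{equation}\label{boxh}
\Box h=F+\sum_{j=1,2}b_j(r)\dv_y(S^{1/2}G_j),
\end{equation}
where $b_1=rb/\delta$, $b_2=b$ and
\[
G_1=2\eta_I\int\delta\psi\,S^{1/2}\nabla_yu\,dr,\qquad G_2=-2\eta_I\int r\psi\,S^{1/2}\nabla_yu\,dr .
\]
As $S^{1/2}\nabla_yu=r^{-1/2}a^{-1}Y$, \eqref{test} yields $\|G_j\|_{L^2(\R\times\Sigma)}\lesssim\lambda^{1/2}c$.

The function $F$ collects the remaining terms, which we measure in $L^2$ with the weight $\langle(t-t_I)/T\rangle$. The terms containing $\psi''$ or $b''$ have norm $\lesssim\delta^{-1}\lambda^{1/2}c$. Those containing a derivative of $\eta_I$ have norm $\lesssim T^{-1}\delta\lambda^{3/2}c$. Both quantities equal $\lambda T^{-1/2}c$. The terms coming from $P_0u$ and from $(\Box-P_0)h$ have norm $\lesssim\lambda c$. Hence
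\[
\|F\|_{L^1L^2}\lesssim\lambda c,\qquad\|F\|\lesssim\lambda^{3/2}c .
\]

We estimate $Qh$ by Duhamel's formula. The contribution of $F$ to $\|Qh\|_{L^qL^p}$ is $\lesssim\lambda^\gamma c$ by \eqref{free}. The dual form of Lemma \ref{lemY} reads
\[
\Big\|\int e^{\mp is|D|}Q\big(b_j\dv_y(S^{1/2}G_j(s))\big)\,ds\Big\|\lesssim\lambda^{1/2}\|G_j\|_{L^2(\R\times\Sigma)} .
\]
Together with \eqref{free} and the Christ--Kiselev lemma, it bounds the contribution of $G_j$ by $\lambda^{\gamma-1}\lambda^{1/2}\|G_j\|\lesssim\lambda^\gamma c$. Thus $\|Qh\|_{L^qL^p}\lesssim\lambda^\gamma c$.

Let $H^s_\lambda$ have norm $\|\langle D/\lambda\rangle^s\cdot\|$. By \eqref{boxh}, $\|\Box h\|_{L^2H^{-1}_\lambda}\lesssim\lambda^{3/2}c$. So \eqref{ell} and Bernstein's inequality in $t$ give $\|(1-Q)h\|_{L^qH^1_\lambda}\lesssim\lambda^{-1/q}c$.

Finally, $\eta_IA=\delta^{-1}\int_\delta^{4\delta}h\,dr$. We apply H\"older's inequality in $r$ to both parts of $h$. For $(1-Q)h$ we also use the embedding $H^{2/q}(\Sigma)\subset L^p(\Sigma)$, where $2/q<1$. This gives
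\[
\delta^{1/p}\|\eta_IA\|_{L^qL^p(\Sigma)}\lesssim\|Qh\|_{L^qL^p}+\delta^{\frac1p-\frac12}\lambda^{\frac2q}\|(1-Q)h\|_{L^qH^1_\lambda}\lesssim\lambda^\gamma c,
\]
because $\delta\ge1/\lambda$ and $\gamma=\frac12-\frac1p+\frac1q$.
\end{proof}

\subsection{The free term and the evanescent term}

\begin{prop}\label{propdec}
On $0<r<r_0$ we can write $u=u_f+u_e$, where
\begin{equation}\label{uf}
\|u_f\|_{L^q(\R,L^p(0<r<r_0))}+\|u_e\|_{L^q(\R,L^p(\delta_*<r<r_0))}\lesssim\lambda^\gamma .
\end{equation}
Moreover, for every large enough integer $M$, all $\delta\in\mathcal D$ and all intervals $I$ of length $\lambda\delta^2$,
\begin{equation}\label{ue}
\|\delta^M\partial_r^Mu_e\|_{L^q(I,L^p(\delta<r<4\delta))}\le C_M\lambda^\gamma .
\end{equation}
\end{prop}

\begin{proof}
Extend $u$ and $f$ to $\R^{1+n}$ by Seeley's operator in $r$ \cite{Se}. The extensions $\tilde u$, $\tilde f$ obey the same bounds and have the same time spectrum. The function $g=\Box\tilde u-\tilde f$ is supported in $\R\times K$. We regard $\Box$ as the Fourier multiplier $|\xi|^2-\tau^2$.

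\medskip\noindent\emph{The free term.} Let $\zeta\in C_0^\infty(-1,1)$ be real, even and equal to $1$ near $0$. Set
\[
z_\pm=i\int_0^{\pm\infty}\zeta(\lambda s)e^{-is\Box}g\,ds=\lambda^{-1}\rho_\pm(\Box/\lambda)g,\qquad\rho_\pm(\omega)=i\int_0^{\pm\infty}\zeta(s)e^{-is\omega}\,ds .
\]
Integration by parts shows that $\tilde\rho_\pm(\omega)=1-\omega\rho_\pm(\omega)$ is a Schwartz function and that $\rho_\pm=O(\langle\omega\rangle^{-1})$. Hence
\[
w_\pm:=\tilde u-z_\pm=\tilde\rho_\pm(\Box/\lambda)\tilde u+\lambda^{-1}\rho_\pm(\Box/\lambda)\tilde f
\]
satisfies $\|w_\pm\|+\lambda^{-1}\|\Box w_\pm\|\lesssim1$. By \eqref{glob}, $\|w_\pm\|_{L^qL^p}\lesssim\lambda^\gamma$. Now let
\[
m_\pm(\xi)=\frac12\pm\frac1{2\pi}\int\zeta(s)\frac{\sin s\xi}s\,ds,\qquad H_\pm=m_\pm(\lambda^{-1/2}D_r).
\]
Then $H_++H_-=1$. Up to constants and a multiple of the identity, $H_\pm$ is the Hilbert transform along the normal lines, smoothly truncated at distance $\lambda^{-1/2}$. So it maps $L^p(|r|<2r_0)$ to $L^p(0<r<r_0)$, uniformly in $\lambda$. We define
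\[
u_f=H_-w_++H_+w_-,\qquad u_e=H_-z_++H_+z_- .
\]
Then $u=u_f+u_e$, and $u_f$ satisfies \eqref{uf}.

\medskip\noindent\emph{A formula for the evanescent term.} Fix $y\in\Sigma$ and write $\nu=\nu(y)$. Decompose $\Box=\Box'+D_\nu^2$, where $D_\nu=-i\nu\cdot\nabla$ has constant coefficients. At the points $x=y+r\nu$ we have
\begin{equation}\label{repr}
u_e(t,x)=\iint\kappa_{\sqrt\lambda}(\sigma,s)\,(e^{-is\Box'}g)(t,x-\sigma\nu)\,d\sigma\,ds,
\end{equation}
where, in the sense of distributions in $\sigma$,
\[
\kappa_\epsilon(\sigma,s)=\frac i{2\pi}\zeta(\epsilon^2s)\int e^{i\sigma\xi-is\xi^2}\big(1_{s>0}\,m_-(\xi/\epsilon)-1_{s<0}\,m_+(\xi/\epsilon)\big)\,d\xi .
\]
By convexity, $g$ is supported in the half-space $(x-y)\cdot\nu\le0$. The same is true of $e^{-is\Box'}g$, since $\Box'$ acts only in $t$ and in the directions orthogonal to $\nu$. So only the values $\sigma\ge r$ occur in \eqref{repr}. There the kernel is described by the following lemma, which is proved in the Appendix.

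\begin{lemma}\label{lemker}
For $0<\epsilon\le1$, $\kappa_\epsilon$ is smooth on $\{\sigma>0\}$. With $\rho=\sigma+|s|^{1/2}$, it satisfies, uniformly in $\epsilon$,
\[
|\partial_\sigma^j\partial_s^l\kappa_\epsilon|\le C_{j,l,N}\,\rho^{-1-j-2l}(1+\epsilon\rho)^{-N}\qquad\text{for all }j,l,N .
\]
\end{lemma}

Let $\delta\in\mathcal D$ and $\epsilon=\delta\sqrt\lambda\le1$, so that $\kappa_{\sqrt\lambda}(\sigma,s)=\delta^{-1}\kappa_\epsilon(\sigma/\delta,s/\delta^2)$. Let $\chi_1$ be smooth, equal to $0$ for $\sigma\le1/2$ and to $1$ for $\sigma\ge3/4$. Set $k=\chi_1(\sigma)\partial_\sigma^M\kappa_\epsilon$, and define $\varphi$ by
\[
\int\varphi(\sigma,\omega)e^{-i\sigma\xi}\,d\sigma=\hat k(\xi,\omega-\xi^2).
\]
For $r\ge\delta$, we differentiate \eqref{repr} along the normal, insert $\chi_1$, and write $\Box'=\Box-D_\nu^2$. This gives
\begin{equation}\label{repr2}
\delta^M\partial_r^Mu_e(t,x)=\int W_\sigma\big(t,x-\delta\sigma\nu(y)\big)\,d\sigma,\qquad W_\sigma=\varphi(\sigma,\delta^2\Box)\big(\delta^2\Box\tilde u-\delta^2\tilde f\big).
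\end{equation}
The functions $W_\sigma$ do not depend on $y$. The map $k\mapsto\varphi$ is continuous on the Schwartz space. By Lemma \ref{lemker}, any prescribed Schwartz seminorm of $\varphi$ is therefore bounded uniformly in $\delta$ and $\lambda$, provided $M$ is large enough. If $\delta=\delta_*$, then $\epsilon=1$ and this holds for $M=0$ as well.

\medskip\noindent\emph{Estimates for $W_\sigma$.} Suppose that $|\varphi_0^{(j)}(\omega)|\le\langle\omega\rangle^{-2}$ for $j\le2$. We claim that $\varphi_0(\delta^2\Box)$ is uniformly bounded in $L^2L^2$ and in $L^\infty L^2$ on functions of frequency $\lambda$. Indeed, let $\beta\in C_0^\infty(\R\setminus0)$ equal $1$ for $1/4\le|\tau|\le4$, and recall that $T=\lambda\delta^2\ge1/\lambda$. For $j\le2$ and each $\xi$,
\[
\int\Big|\partial_\tau^j\Big(\beta(\tau/\lambda)\varphi_0\big(\delta^2(|\xi|^2-\tau^2)\big)\Big)\Big|\,d\tau\lesssim T^{j-1}.
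\]
So the convolution kernel in $t$ has norm $\lesssim T^{-1}\langle t/T\rangle^{-2}$ as an operator on $L^2(\R^n)$, which proves the claim.

Since $\delta^2\lambda\le1$, we deduce, for $\varrho\in\{2,\infty\}$, $|\alpha|\le n$ and $N=2n+2$,
\[
\lambda^{-|\alpha|}\|\partial_x^\alpha W_\sigma\|_{L^\varrho L^2}+\delta^2\|\Box W_\sigma\|_{L^\varrho L^2}\lesssim\langle\sigma\rangle^{-N}.
\]
Then \eqref{win} and Sobolev embedding give
\begin{equation}\label{Ws}
\|W_\sigma\|_{L^q(I,L^p)}\lesssim\lambda^\gamma\langle\sigma\rangle^{-N},\qquad\|W_\sigma\|_{L^q(\R,L^\infty)}\lesssim\lambda^n\langle\sigma\rangle^{-N}.
\end{equation}
When $\delta=\delta_*$, \eqref{glob} gives the first bound with $I$ replaced by $\R$.

We insert these bounds in \eqref{repr2}. If $|\delta\sigma|\le r_0$, the map $x\mapsto x-\delta\sigma\nu(y)$ is a translation of the coordinate $r$ inside $|r|<2r_0$, and the first bound in \eqref{Ws} applies. Otherwise $|\sigma|\ge r_0\lambda^{1/2}$, and the second bound shows that these values of $\sigma$ contribute $O(1)$. This proves \eqref{ue}. The case $\delta=\delta_*$, $M=0$ proves the bound for $u_e$ in \eqref{uf}.
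\end{proof}

\subsection{End of the proof of Proposition \ref{propmain}}

Set $\mu=\min(p,q)>2$. Choose $M$ so large that \eqref{ue} holds and $\mu M/(M+4)\ge2$. Let $\phi\in C_0^\infty(1,2)$ satisfy $\int\phi=1$ and $\int s^j\phi\,ds=0$ for $1\le j<M$. Define
\[
\Phi_\epsilon v(r)=\int\phi(s)v(r+\epsilon s)\,ds,\qquad\bar u_\delta=(\Phi_\delta u)|_{r=0}.
\]
The region $r>\delta_*$ is controlled by \eqref{uf}. On the layer $\delta<r<2\delta$, $\delta\in\mathcal D$, we write $u=\bar u_\delta+(u-\bar u_\delta)$.

\medskip\noindent\emph{The averages.} For $\delta<\delta_*$ set $d_\delta(t)=\delta^{1/p}\|\bar u_\delta-\bar u_{2\delta}\|_{L^p(\Sigma)}$, and set $d_{\delta_*}(t)=\delta_*^{1/p}\|\bar u_{\delta_*}\|_{L^p(\Sigma)}$. Proposition \ref{proplow} and \eqref{sumc} for $\delta<\delta_*$, and \eqref{uf} for $\delta=\delta_*$, give $\sum_\delta\|d_\delta\|_{L^q}^2\lesssim\lambda^{2\gamma}$. By telescoping,
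\[
\delta^{1/p}\|\bar u_\delta\|_{L^p(\Sigma)}\le\sum_{\delta'\ge\delta}(\delta/\delta')^{1/p}d_{\delta'} .
\]
Young's and Minkowski's inequalities then yield
\begin{equation}\label{avg}
\Big\|\Big(\sum_{\delta\in\mathcal D}\delta\|\bar u_\delta\|_{L^p(\Sigma)}^p\Big)^{1/p}\Big\|_{L^q(\R)}\lesssim\lambda^\gamma .
\end{equation}

\medskip\noindent\emph{The oscillation in a cell.} Consider the cell $t\in I$, $\delta<r<2\delta$. For $\Lambda\ge1$ and $\epsilon=\delta/\Lambda$, write
\begin{equation}\label{three}
u-\bar u_\delta=(u_f-\Phi_\epsilon u_f)+(\Phi_\epsilon u-\bar u_\delta)+(u_e-\Phi_\epsilon u_e).
\end{equation}
Whatever $\Lambda$ is, the first term is bounded pointwise by a constant times the Hardy--Littlewood maximal function of $u_f$ in $r$. By \eqref{uf}, its total contribution over all cells is $O(\lambda^\gamma)$.

For each fixed $r$, the second term and its image under $\delta\partial_r$ are averages of the form considered in Proposition \ref{proplow}, multiplied by $O(\Lambda^4)$. We bound the supremum in $r$ by $\delta^{-1}\int_\delta^{2\delta}(|\cdot|+|\delta\partial_r\cdot|)\,dr$ and use Minkowski's inequality. The $L^qL^p$ norm of this term on the cell is then $\lesssim\lambda^\gamma\Lambda^4c_{\delta,I}$.

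By Taylor's formula and \eqref{ue}, the third term has norm $\lesssim\lambda^\gamma\Lambda^{-M}$ on the cell.

After enlarging the $c_{\delta,I}$ slightly, we may assume that they are positive. We choose
\[
\Lambda=\max\big(1,c_{\delta,I}^{-1/(M+4)}\big).
\]
The last two terms of \eqref{three} then have norm $\lesssim\lambda^\gamma c_{\delta,I}^{M/(M+4)}$. For functions $g_i$ with disjoint supports one has $\|\sum g_i\|_{L^qL^p}^\mu\le\sum\|g_i\|_{L^qL^p}^\mu$. By \eqref{sumc} and the choice of $M$, the sum over all cells is $O(\lambda^\gamma)$.

\medskip\noindent\emph{The last layer.} There remains the region $r<\delta_0$, where $\delta_0=\min\mathcal D\simeq1/\lambda$. The function $\bar u_{\delta_0}$ is controlled by \eqref{avg}. Let $v=u-\bar u_{\delta_0}$ on $0<r<2\delta_0$. By \eqref{poinc} and Lemma \ref{lemsm}, $\|v\|\lesssim\lambda^{-1/2}$. Bernstein's inequality in $t$ gives $\|v\|_{L^{q_1}L^2}\lesssim\lambda^{-1/q_1}$ for all $q_1\ge2$. We also have $\|\partial^\alpha v\|_{L^\infty L^2}\lesssim\lambda^{|\alpha|}$.

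Put $s=n(\frac12-\frac1p)$ and $\vartheta=s/j$, with $j$ so large that $q_1=q(1-\vartheta)\ge2$. The Gagliardo--Nirenberg inequality with $j$ derivatives, applied at scale $1/\lambda$, gives
\[
\|v\|_{L^qL^p}\lesssim\lambda^s\|v\|_{L^{q_1}L^2}^{1-\vartheta}\lesssim\lambda^{s-1/q}=\lambda^\gamma .
\]
This proves Proposition \ref{propmain}, and with it Theorem \ref{thmloc}.

\section{Strichartz estimates for Maxwell's equations outside a convex obstacle in $\R^3$}

We now work under the Assumptions \ref{as2}. Place the origin in the interior of $K$. Let $\chi$ be the cutoff used above, fix $R$ with $\operatorname{supp}\chi\subset B_{R-2}$, and set $\Omega_R=\Omega\cap B_R$.

The kernel of $\A$ contains $(\nabla\phi,\nabla\psi)$ for all $\phi,\psi\in C_0^\infty(\overline\Omega)$ with $\phi$ constant on $\Sigma$. So the fields of $\HH$ satisfy
\begin{equation}\label{constr}
\dv E=\dv B=0,\qquad\nu\cdot B|_\Sigma=0,\qquad\int_\Sigma\nu\cdot E=0 .
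\end{equation}
On such fields $\A^2=-\Delta$. The regularity theory of the div--curl system \cite[Chapter 5]{Ta} gives, for $v\in\HH\cap D(\A^j)$,
\begin{equation}\label{reg}
\|v\|_{H^j(\Omega_{R-1})}\lesssim\sum_{i\le j}\|\A^iv\|_{L^2(\Omega_R)},\qquad\|v\|_{H^j(\Omega)}\lesssim\sum_{i\le j}\|\A^iv\| .
\end{equation}

In the rest of this section $u=(E,B)=e^{-it\A}u_0$, where $u_0\in\HH$, $\|u_0\|=1$, and $u_0$ is spectrally localized to $\lambda/2\le|\A|\le2\lambda$ for some $\lambda>0$. Then $u$ is smooth and $\Box u=0$. Moreover $u$ satisfies conditions of the form \eqref{bc}. Indeed, $E$ is normal on $\Sigma$, so $\dv E=0$ becomes
\[
\nu\cdot\partial_\nu E=-(\operatorname{tr}S)\,\nu\cdot E .
\]
The field $B$ is tangent on $\Sigma$, and $\nu\times\curl B=\nu\times\partial_tE=0$. Hence the tangential part of $\partial_\nu B$ equals $-SB$.

\subsection{Local energy decay}

\begin{prop}\label{propled}
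We have $\|u\|_{L^2(\R\times\Omega_R)}\lesssim\min(1,\lambda)$.
\end{prop}

\begin{proof}
\emph{High frequencies.} Let $\lambda$ be large, $0<\epsilon\le1$ and $v=\eta(\epsilon t)u$. The number $A=1+\|v\|_{L^2(\R\times\Omega_R)}$ is finite, and we show that it is bounded. We have $\|\Box v\|_{L^1L^2}+\|\Box v\|\lesssim\lambda$. Since $\A u=i\partial_tu$ and $v$ has frequency $\lambda$, \eqref{reg} gives
\[
\|\partial^\alpha v\|_{L^2(\R\times\Omega_{R-1})}\lesssim\lambda^{|\alpha|}A .
\]
The trace inequality then bounds $v$ and $\nabla v$ in $L^2(\R\times\Sigma)$ by $\lambda^{1/2}A$ and $\lambda^{3/2}A$. By \eqref{bc} and Lemma \ref{lemsm}, $\|\N\partial_r(\chi v)\|\lesssim\lambda^{1/2}A$.

Set $\delta=\lambda^{-2/3}$. We apply \eqref{poinc}, first on $(0,\lambda^{-1/2})$ and then on $(0,\delta)$, and interpolate with the bound for the second derivatives. This gives
\begin{equation}\label{thin}
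\|v\|_{L^2(\R\times\Sigma)}\lesssim\lambda^{\frac14}A,\qquad\|v\|_{L^2(r<\delta)}\lesssim\lambda^{-\frac1{12}}A,\qquad\|\nabla v\|_{L^2(r<\delta)}\lesssim\lambda^{1-\frac1{24}}A .
\end{equation}

We now use a Morawetz multiplier, modified in the layer $r<\delta$ so that it is tangent to $\Sigma$. Let $\chi_0$ be smooth and non-increasing on $[0,\infty)$, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. Set
\[
X=\frac x{\langle x\rangle}-\chi_0(r/\delta)\,\frac{y\cdot\nu(y)}{\langle y\rangle}\,\nu(y),\qquad Gv=X\cdot\nabla v+\tfrac12(\dv X)v .
\]
Since $X$ is tangent to $\Sigma$, $G$ is skew-symmetric. Integration by parts gives
\begin{multline}\label{mor}
\re(\Box v,Gv)=\int_{\R\times\Omega}\Big(\sum_{j,k}\partial_jX_k\re\langle\partial_jv,\partial_kv\rangle-\tfrac14(\Delta\dv X)|v|^2\Big)\\
+\int_{\R\times\Sigma}\Big(\re\langle\partial_\nu v,Gv\rangle-\tfrac14(\partial_\nu\dv X)|v|^2\Big).
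\end{multline}
The left side is $O(\lambda^2)$. As $y\cdot\nu\ge0$, $\chi_0'\le0$ and $\Delta^2\langle x\rangle=-15\langle x\rangle^{-7}\le0$, the first integrand is at least
\[
\langle x\rangle^{-3}|\nabla v|^2-C1_{r<\delta}\big(|\nabla v|^2+\delta^{-3}|v|^2\big).
\]
On $\Sigma$, both $\dv X$ and $\partial_\nu\dv X$ are bounded. By \eqref{bc}, both $(1-\Pi)\partial_\nu v$ and $\Pi(X\cdot\nabla v)=-(X\cdot\nabla\Pi)v$ are $O(|v|)$. So the second integrand is $O(|v||\nabla v|+|v|^2)$. From \eqref{thin} and \eqref{mor} we obtain
\[
\|\nabla v\|_{L^2(\R\times\Omega_R)}^2\lesssim\lambda^2+\lambda^{2-\frac1{12}}A^2 .
\]
On the other hand, the frequency localization and Maxwell's equations give
\[
\lambda\|v\|_{L^2(\R\times\Omega_R)}\lesssim\|\partial_tv\|_{L^2(\R\times\Omega_R)}\lesssim1+\|\nabla v\|_{L^2(\R\times\Omega_R)} .
\]
Thus $A^2\lesssim1+\lambda^{-1/12}A^2$, and $A\lesssim1$ for $\lambda\ge\lambda_0$. It remains to let $\epsilon\to0$.

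\medskip\noindent\emph{Bounded frequencies.} Let $R_0(z)=(-\Delta-z^2)^{-1}$ on $\R^3$, for $\im z>0$. The next lemma is proved in the Appendix.

\begin{lemma}\label{lemres}
Let $\im z>0$, $|z|\le5\lambda_0$ and $g\in\HH\cap D(\A)$. Then, uniformly in $z$,
\[
\|(\A-z)^{-1}g\|_{L^2(\Omega_R)}\lesssim\|R_0(z)(1-\chi)(\A+z)g\|_{L^2(B_R)}+\|g\|_{L^2(\Omega_R)} .
\]
\end{lemma}

Let $\lambda\le\lambda_0$. By Hardy's inequality, $\|R_0(i\lambda)F\|_{L^2(B_R)}\lesssim\|\nabla R_0(i\lambda)F\|\lesssim\lambda^{-1}\|F\|$. So the lemma, with $z=i\lambda$ and $g=(\A-i\lambda)u_0$, gives $\|u_0\|_{L^2(\Omega_R)}\lesssim\lambda$.

In $\R^3$, Plancherel's theorem in $t$ and the Cauchy--Schwarz inequality on spheres give $\|e^{it|D|}F\|_{L^2(\R\times B_R)}\lesssim\||D|F\|$. Since $R_0(z)=\int_0^\infty e^{izt}|D|^{-1}\sin(t|D|)\,dt$, it follows that
\[
\int_\R\|R_0(k+i\epsilon)F\|_{L^2(B_R)}^2\,dk\lesssim\|F\|^2 .
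\]
We use this with $F=(1-\chi)\A u_0$ and with $F=(1-\chi)u_0$, and apply the lemma to $g=u_0$. For $0<\epsilon\le\lambda$ we find
\[
\int_{|k|\le4\lambda}\|(\A-k-i\epsilon)^{-1}u_0\|_{L^2(\Omega_R)}^2\,dk\lesssim\lambda^2 .
\]
The same bound holds with $-\epsilon$ in place of $\epsilon$, because $(E,B)\mapsto(E,-B)$ anticommutes with $\A$. Up to a constant, the Fourier transform of $e^{-\epsilon|t|}u$ is the difference of these two resolvents applied to $u_0$. For $|k|\ge4\lambda$ this difference is $O(\epsilon/k^2)$. Plancherel's theorem and the limit $\epsilon\to0$ complete the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thmmax}}

By \eqref{lp} and density, it suffices to show that $\|u\|_{L^qL^p}\lesssim\lambda^\gamma$ for $u$ as above. We may assume that $(q,p)$ is sharp. Indeed, the other pairs with the same $p$ then follow from Bernstein's inequality in $t$. Applying Proposition \ref{propled} to the fields $\A^iu$ and using \eqref{reg}, we get
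\begin{equation}\label{ledH}
\|\partial^\alpha u\|_{L^2(\R\times\Omega_{R-1})}\lesssim\min(1,\lambda)\max(1,\lambda)^{|\alpha|} .
\end{equation}

\begin{itemize}
\item \emph{The term $\chi u$.} If $\lambda$ is large, \eqref{bc}, \eqref{reg} and \eqref{ledH} show that $\chi u$ satisfies the Assumptions \ref{as3}, and Proposition \ref{propmain} applies. If $\lambda$ is bounded, Bernstein's inequality in $t$, Sobolev embedding and \eqref{ledH} give
\[
\|\chi u\|_{L^qL^p}\lesssim\lambda^{\frac12-\frac1q}\|\chi u\|_{L^2H^2}\lesssim\lambda^{\frac32-\frac1q}\lesssim\lambda^\gamma .
\]

\item \emph{The term $v=(1-\chi)u$.} On $\R^{1+3}$ it solves $\Box v=F$, where $F=[\Delta,\chi]u$ is supported in $\R\times B_R$ and $\|F\|\lesssim\lambda$ by \eqref{ledH}. The initial data satisfy $\|v(0)\|+\lambda^{-1}\|\partial_tv(0)\|\lesssim1$. Duhamel's formula, the first estimate in \eqref{free}, the dual of the second one and the Christ--Kiselev lemma give
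\[
\|Qv\|_{L^qL^p}\lesssim\lambda^\gamma+\lambda^{\gamma-1}\|F\|\lesssim\lambda^\gamma .
\]
For the remaining part let $s=3(\frac12-\frac1p)\in(0,\frac32)$. We have $|\xi|^s(\lambda^2+|\xi|^2)^{-1}\lesssim\lambda^{s-3/2}|\xi|^{-1/2}$. Since $F$ has compact support in $x$, \eqref{ell} yields
\[
\|(1-Q)v\|_{L^2\dot H^s}\lesssim\lambda^{s-\frac32}\|F\|_{L^2\dot H^{-1/2}}\lesssim\lambda^{s-\frac12} .
\]
Sobolev embedding and Bernstein's inequality in $t$ then give $\|(1-Q)v\|_{L^qL^p}\lesssim\lambda^{s-1/q}=\lambda^\gamma$.
\end{itemize}
This proves Theorem \ref{thmmax}.

\section{Appendix}

\subsection{Proof of Lemma \ref{lemker}}

Consider first $s<0$. The derivative of $m_+$ is a Schwartz function, and $m_+$ tends to $1$ at $+\infty$ and to $0$ at $-\infty$. Hence
\[
m_+(\xi)=\psi_0(\xi)+\sum_{i\ge0}\psi(2^{-i}\xi),
\]
with $\psi_0$ in the Schwartz space and $\psi\in C_0^\infty(0,\infty)$.

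In the term with index $i$, put $\mu=2^i\epsilon$ and replace $\xi$ by $\mu\xi$. The phase becomes $\mu\sigma\xi+\mu^2|s|\xi^2$. On the support of $\psi$ its derivative is comparable to $\mu\sigma+\mu^2|s|$, and its second derivative is bounded by a multiple of this quantity. A derivative falling on $\zeta(\epsilon^2s)$ costs $\epsilon^2\le\mu^2$. So, by integration by parts, this term contributes
\[
O\big(\mu^{1+j+2l}(1+\mu\rho)^{-N'}\big)
\]
to $\partial_\sigma^j\partial_s^l\kappa_\epsilon$, for every $N'$. The term $\psi_0$ obeys the same bound with $\mu=\epsilon$. Indeed, $\epsilon^2|s|\le1$ on the support of $\zeta(\epsilon^2s)$, so that $e^{-i\epsilon^2s\xi^2}\psi_0(\xi)$ stays bounded in the Schwartz space. Summing over $\mu$, with $N'=N+j+2l+2$, gives the stated estimate. The case $s>0$ follows by changing $\xi$ into $-\xi$, since $m_-(\xi)=m_+(-\xi)$.

It remains to check smoothness across $s=0$. Since $m_++m_-=1$, the jump of $\partial_s^l\kappa_\epsilon$ at $s=0$ is
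\[
\frac i{2\pi}\int e^{i\sigma\xi}(-i\xi^2)^l\,d\xi .
\]
This distribution is supported at $\sigma=0$, so the jump vanishes for $\sigma>0$.

\subsection{Proof of Lemma \ref{lemres}}

Suppose that the estimate fails. Then there are $z_j$ and $g_j$ such that $v_j=(\A-z_j)^{-1}g_j$ has norm $1$ in $L^2(\Omega_R)$, while $g_j\to0$ in $L^2(\Omega_R)$ and
\[
w_j=R_0(z_j)(1-\chi)(\A+z_j)g_j\longrightarrow0\quad\text{in }L^2(B_R).
\]
Since $(-\Delta-z_j^2)v_j=(\A+z_j)g_j$ in $\Omega$, we have
\begin{equation}\label{out}
(1-\chi)v_j=w_j+R_0(z_j)[\Delta,\chi]v_j .
\end{equation}
By \eqref{reg}, $v_j$ is bounded in $H^1(\Omega_{R-1})$. Along a subsequence, $z_j\to z$ and $v_j\to v$, weakly in $H^1(\Omega_{R-1})$ and strongly in $L^2(\Omega_{R-1})$. The kernels $e^{iz_j|x-x'|}/(4\pi|x-x'|)$ converge in $L^2(B_R\times B_R)$. So \eqref{out} shows that $v_j\to v$ in $L^2(\Omega_R)$, where $v$ is extended to $\Omega$ by
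\[
(1-\chi)v=R_0(z)[\Delta,\chi]v .
\]
In particular $v\ne0$. The field $v=(E,B)$ satisfies $\nu\times E|_\Sigma=0$. It also satisfies \eqref{constr} and the differential equation $\A v=zv$, first in $\Omega_R$ and then in $\Omega$ by analyticity. We distinguish three cases.

If $\im z>0$, then $v$ decays exponentially, and $v=0$ because $\A$ is self-adjoint.

If $z$ is real and non-zero, the components of $v$ satisfy the Sommerfeld radiation condition. For solutions of Maxwell's equations this is equivalent to the Silver--M\"uller condition. A radiating solution with $\nu\times E|_\Sigma=0$ vanishes identically \cite[Chapter 6]{CoK}, so again $v=0$.

If $z=0$, then $E$ and $B$ are curl free, divergence free and tend to $0$ at infinity. As $\Omega$ is simply connected, each of them is the gradient of a harmonic function $\phi$ which tends to $0$ at infinity, and
\[
\int_\Omega|\nabla\phi|^2=-\int_\Sigma\bar\phi\,\partial_\nu\phi .
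\]
For $B$ we have $\partial_\nu\phi=0$. For $E$, the function $\phi$ is constant on $\Sigma$ and $\int_\Sigma\partial_\nu\phi=0$ by \eqref{constr}. Thus $v=0$ in this case too, which is a contradiction.

\end{document}
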